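\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\FS}{\mathrm{FS}}

\title[Limits of Calabi-Yau degenerations]{Gromov-Hausdorff limits of Calabi-Yau degenerations and the essential skeleton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Gromov-Hausdorff limit of the rescaled Ricci-flat metrics on a polarized degeneration of Calabi-Yau manifolds is homeomorphic to the essential skeleton, as conjectured by Kontsevich and Soibelman. The main tool is a local Poincar\'e inequality for functions in the complex Sobolev space, weighted by an extremal section of the polarization.
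\end{abstract}

\maketitle

\noindent {\bf Classification AMS 2020:} 32Q25, 53C23, 32U15, 14J33.

\section{Introduction}

The behaviour of Ricci-flat K\"ahler metrics under a degeneration of the complex structure is a central question of K\"ahler geometry, largely because of its role in mirror symmetry. Kontsevich-Soibelman \cite{KS1} and Gross-Wilson \cite{GW} predicted that near a large complex structure limit, an $n$-dimensional Calabi-Yau manifold of unit diameter collapses to a space of real dimension $n$. Kontsevich-Soibelman \cite{KS2} conjectured further that this space is homeomorphic to a polyhedron determined by the degeneration, now called the essential skeleton \cite{MN,NX}. Results in this direction are available for abelian varieties \cite{Od}, K3 surfaces \cite{GW,OO}, some hyperk\"ahler manifolds \cite{GTZ} and special families of hypersurfaces \cite{SZ,Li2,AHJMM}. For arbitrary degenerations, Li \cite{Li1} bounded the potentials and Li-Tosatti \cite{LT} found the order of the diameter. The works of Li \cite{Li3,Li4,Li5} and Blum-Liu \cite{BL} describe the limit of the potentials and, for maximal degenerations, the metrics on a region of almost full volume. This description leaves open whether distant points of the skeleton can be joined by short paths running outside that region.

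In this paper we show that they cannot, and we determine the topology of the limits for all polarized degenerations, maximal or not. To our knowledge this was open already for threefolds. We first fix the setting.

Let $S$ be a smooth affine curve and let $t$ be a regular function which is a local coordinate at a point $0\in S$. Let $X\to S\setminus\{0\}$ be a smooth projective family, polarized by $L$, whose fibres $X_t$ are connected, of dimension $n$, and have trivial canonical bundle. A finite base change and the passage to a power of $L$ only rescale the metrics considered below. So, by semistable reduction \cite{KKMS}, we assume that $(X,L)$ extends to a family $(\cX,\cL)$ over $S$ with the following properties:
\begin{itemize}
\item $\cX$ is smooth and $\cL$ is relatively very ample;
\item the central fibre $\cX_0=\sum_{i\in I}E_i$ is reduced with simple normal crossings;
\item every non-empty intersection $E_J:=\bigcap_{i\in J}E_i$ is connected.
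\end{itemize}
The \emph{dual complex} $\Delta\subset\R^I$ is the union of the simplices
\[
\Delta_J:=\Big\{x\in\R_{\ge0}^I:\ \sum x_i=1,\ x_i=0\text{ for }i\notin J\Big\},\qquad E_J\ne\varnothing .
\]
After shrinking $S$, there is a section $\Omega$ of $K_{\cX/S}$ with divisor $\sum a_iE_i$ and $\min a_i=0$. The \emph{essential skeleton} $\Sk$ is the union of the faces $\Delta_J$ such that $a_i=0$ for all $i\in J$. Put $m:=\dim\Sk$. Large complex structure limits correspond to $m=n$.

Put $\ell:=-\log|t|$. Let $\omega_t$ be the Ricci-flat K\"ahler form on $X_t$ in the class $\ell^{-1}c_1(L)$, and let $d_t$ be its distance. When $m\ge1$, the diameter of $(X_t,d_t)$ is bounded from above and away from zero \cite{LT}, so every sequence $t\to0$ has a subsequence with a Gromov-Hausdorff limit. Our main result is the following.

\begin{theorem}\label{main}
Assume that $m\ge1$. There are constants $C,\beta>0$ with the following property. If $(B,d)$ is the Gromov-Hausdorff limit of $(X_t,d_t)$ along a sequence $t\to0$, then there is a homeomorphism $p:\Sk\to B$ such that
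\[
\exp\big(-C|x-x'|^{-\beta}\big)\le d\big(p(x),p(x')\big)\le C|x-x'|^{1/2}
\]
for all distinct $x,x'\in\Sk$.
\end{theorem}

Combining it with the known topology of the skeleton, we obtain in dimension three the sphere predicted in \cite{GW,KS1}.

\begin{corollary}\label{sphere}
Assume that $m=n$, that $X_t$ is simply connected and that $h^{q,0}(X_t)=0$ for $0<q<n$. Then every limit $B$ is an $n$-dimensional pseudo-manifold with the rational homology of the sphere. If $n=3$, then $B$ is homeomorphic to $S^3$.
\end{corollary}

The first step of the proof builds on an idea of Vu \cite{Vu1} and Do-Nguyen-Vu \cite{DNV}. They regard cut-offs of the distance as elements of the complex Sobolev space of Dinh-Sibony \cite{DS}, that is, as functions $u$ for which $du\wedge d^cu$ is dominated by a closed positive current. They then obtain local geometric estimates by trading this current for a cohomologous one with bounded relative potential. Their estimates concern a fixed manifold, but the complex Sobolev viewpoint survives degeneration.

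First, we restrict the dominating form to algebraic curves, in the spirit of the slicing argument of \cite{Vu2}. This shows that distance functions and bounded $\omega_t$-psh functions converge to H\"older functions on $\Sk$, and it gives a continuous surjection $p:\Sk\to B$. A related use of distance functions appears in \cite{LT}.

The difficulty is the injectivity of $p$. In problems with a fixed base, such as \cite{LTZ,GSS}, distances are bounded from below by a Schwarz lemma or by a positivity assumption, and neither is available here. We prove instead a Poincar\'e inequality, localized on a small ball, in which the metric may be replaced by any cohomologous form with bounded potential (Theorem~\ref{poincare}). It comes from H\"ormander's estimate on the complement of a divisor, read as a complex Brascamp-Lieb inequality as in \cite{Be}. The holomorphic term in that estimate must be asymptotically constant. We achieve this by choosing the divisor through an $L^q$ extremal problem with $q\to0$ (Theorem~\ref{extremal}). Extremal problems of this type are used in \cite{BP}. Our section plays a role similar to that of the theta functions in \cite{Li4,BL}, but we do not use the results of those papers. The Poincar\'e inequality gives exponential integrability of $\omega_t$-psh functions on small balls. Together with the weak Harnack inequality, this forces the coordinates of $\Sk$ to be continuous on $B$.

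Theorem~\ref{main} is the topological part of the Kontsevich-Soibelman conjecture. We do not prove that the limit distance is independent of the sequence, or that the singular set of $B$ has codimension two.

Section~\ref{sec-known} collects the known results that we need. Limits of complex Sobolev functions are studied in Section~\ref{sec-sob}, and the extremal sections are constructed in Section~\ref{sec-ext}. We prove the Poincar\'e inequality in Section~\ref{sec-poin}, an oscillation estimate in Section~\ref{sec-osc}, and the main results in Section~\ref{sec-main}.

\section{Degenerating Calabi-Yau metrics}\label{sec-known}

We assume $m\ge1$ from now on. The parameter $t$ tends to $0$ along a sequence, and we extract subsequences without changing the notation. The letters $C,c$ denote positive constants that depend only on the degeneration. The symbol $o(1)$ denotes a quantity that tends to $0$ with $t$ when the other parameters are fixed. We put $d^c:=\frac{i}{2\pi}(\overline\partial-\partial)$.

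Let $|\cdot|_0$ be a Fubini-Study metric on $\cL$, with curvature form $\omega_{\FS}$. Write
\[
\omega_t=\ell^{-1}\omega_{\FS}+dd^c\varphi_t,\qquad \sup_{X_t}\varphi_t=0 .
\]
The metric $|\cdot|_t:=|\cdot|_0\,e^{-\ell\varphi_t}$ on $L|_{X_t}$ has curvature $\ell\omega_t$. We use the same symbols for the induced metrics on $L^k$. Let $\mu_t$ be the probability measure proportional to $\omega_t^n$. It is also proportional to $|\Omega_t|^2$, where $\Omega_t:=\Omega|_{X_t}$.

\begin{theorem}[\cite{Li1,LT}]\label{known}
We have $\|\varphi_t\|_{L^\infty}\le C$ and $\operatorname{diam}(X_t,d_t)\le C$.
\end{theorem}

The first bound is Li's uniform Skoda inequality combined with Ko{\l}odziej's estimate. By the second bound and the Bishop-Gromov inequality, the balls of $d_t$ satisfy
\begin{equation}\label{BG}
\mu_t\big(B_t(y,R\rho)\big)\le R^{2n}\mu_t\big(B_t(y,\rho)\big),\qquad \mu_t\big(B_t(y,\rho)\big)\ge c\rho^{2n}
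\end{equation}
for $R\ge1\ge\rho>0$.

\begin{lemma}\label{harnack}
Let $u$ be an $\omega_t$-psh function, let $y\in X_t$, and put $M(\rho):=\sup_{B_t(y,\rho)}u$. Then
\[
\frac1{\mu_t(B_t(y,\rho))}\int_{B_t(y,\rho)}\big(M(2\rho)-u\big)\,d\mu_t\le C\big(M(2\rho)-M(\rho)+\rho^2\big).
\]
\end{lemma}

\begin{proof}
The Laplacian of $u$ is at least $-C$. Hence $M(2\rho)-u+C(4\rho^2-\tau^2)$, with $\tau\in\R$, is non-negative and superharmonic on the ball of radius $2\rho$ about $(y,0)$ in the Ricci-flat manifold $X_t\times\R$. By the weak Harnack inequality (see \cite{SC}), its mean on the concentric ball of radius $3\rho/2$ is at most a dimensional constant times its infimum there. The lemma follows from \eqref{BG}.
\end{proof}

Let $P\in\cX_0$, and number the components through $P$ as $E_0,\ldots,E_j$. A \emph{chart} centred at $P$ is a polydisc $U$ whose coordinates $z_0,\ldots,z_n$ are \emph{rational} functions on $\cX$, such that $t=z_0\cdots z_j$, $E_i\cap U=\{z_i=0\}$ for $i\le j$, and no other component meets $\overline U$. We call $\{0,\ldots,j\}$ its index set, and we write $U'$ for the concentric polydisc of half the radius. We fix finitely many charts such that the sets $U'$ cover $\cX_0$ and every $J$ with $E_J\neq\varnothing$ occurs as an index set.

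On $X_t\cap U$ we use the coordinates
\[
\zeta_i:=\log z_i\quad(1\le i\le j),\qquad \zeta_i:=z_i\quad(j<i\le n).
\]
The forms $d\zeta_i$ are a frame of the relative logarithmic cotangent bundle. So on overlaps the coordinate changes in the variables $\zeta$ are locally bi-Lipschitz, uniformly in $t$. We also have
\begin{equation}\label{omega}
\Omega_t=(\text{unit on }U)\cdot\prod_{i\le j}z_i^{a_i}\ d\zeta_1\wedge\cdots\wedge d\zeta_n .
\end{equation}
A \emph{cell} is a polydisc in the coordinates $\zeta$, of fixed small radius, centred at a point of $X_t\cap U'$.

Let $\sigma_i$ be the canonical section of $\mathcal O(E_i)$, and fix a smooth metric on this bundle. Define
\[
\Log_t:=\big(-\ell^{-1}\log|\sigma_i|\big)_{i\in I}:X_t\to\R^I .
\]
This map sends $X_t\cap U'$ to the $O(1/\ell)$-neighbourhood of $\Delta_J$, where $J$ is the index set of $U$. Let $\Lambda_t(y)$ be a Borel choice of a point of $\Sk$ nearest to $\Log_t(y)$.

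\begin{proposition}\label{skeleton}
\emph{(i)} The skeleton is the union of its $m$-dimensional faces.

\emph{(ii)} For such a face $\Delta_J$, the residue $\Omega_J$ of $\Omega$ is a non-zero holomorphic form of top degree on $E_J$. The total mass of $|\Omega_t|^2$ is comparable to $\ell^m$. The image of $\mu_t$ under $y\mapsto(\Log_t(y),y)\in\R^I\times\cX$ converges weakly to a positive multiple of $\sum_J\mathrm{Leb}_{\Delta_J}\otimes|\Omega_J|^2$, the sum being over these faces.

\emph{(iii)} A rational function on $E_J$ which is square integrable for $|\Omega_J|^2$ is constant.
\end{proposition}

\begin{proof}
Part (i) is proved in \cite{NX}. Part (ii) follows by integrating \eqref{omega}; see \cite{BJ}.

If $g$ is as in (iii), then $g\Omega_J$ is holomorphic, so it suffices to know that $h^0(K_{E_J})\le1$. By \cite{NX}, $\Sk$ is the dual complex of a minimal dlt model. The monomial valuation given by a general point of $\Delta_J$ has residue field $\C(E_J)$, so $E_J$ is birational to a stratum $W$ of that model. The variety $W$ is normal and projective. By adjunction, $-K_W$ is numerically equivalent to an effective $\Q$-divisor. Thus $h^0(K_{E_J})\le h^0(W,K_W)\le1$.
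\end{proof}

Let $\mu_0$ be the limit of $(\Lambda_t)_*\mu_t$. By (i) and (ii), it gives mass at least $c\rho^m$ to every ball of $\Sk$ of radius $\rho\le1$. We say that functions $u_t$ on $X_t$ \emph{converge in measure} to a continuous function $u$ on $\Sk$ if
\[
\mu_t\{|u_t-u\circ\Lambda_t|>\epsilon\}\to0\qquad\text{for every }\epsilon>0 .
\]

\section{Limits of complex Sobolev functions}\label{sec-sob}

For $A>0$, let $W^*_t(A)$ be the set of Lipschitz functions $u$ on $X_t$ such that $du\wedge d^cu\le T$ almost everywhere, for some smooth closed semi-positive form $T$ cohomologous to $A\omega_t$. A $1$-Lipschitz function for $d_t$ belongs to $W_t^*(1)$. A smooth $\omega_t$-psh function $u$ with $|u|\le M$ belongs to $W^*_t(2M)$, because
\[
du\wedge d^cu\le 2M\omega_t+\tfrac12dd^c(u+M)^2 .
\]
The main result of this section says that such functions depend, in the limit, only on $\Log_t$.

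\begin{theorem}\label{limit}
Let $u_t\in W_t^*(A)$ be uniformly bounded. After extraction, there is a function $u$ on $\Delta$ with $|u(x)-u(x')|\le C\sqrt A\,|x-x'|^{1/2}$ such that:
\begin{itemize}
\item[(i)] if $\Log_t(y_t)\to x$, then the mean of $|u_t-u(x)|^2$ on a cell centred at $y_t$ tends to $0$;
\item[(ii)] $u_t$ converges to $u|_{\Sk}$ in measure.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a chart $U$ with index set $J$. A \emph{line} is a disc or an annulus in $X_t\cap U$ obtained by fixing all the coordinates $\zeta_i$ but one. Since the $z_i$ are rational, a line is an open subset of an algebraic curve in $X_t$ whose degree is at most $C$, by B\'ezout's theorem. The integral over this curve of the form dominating $du_t\wedge d^cu_t$ is at most $CA/\ell$. By Fubini's theorem,
\begin{equation}\label{line}
\int_{\Gamma}du_t\wedge d^cu_t\le CA/\ell\qquad\text{for almost every line }\Gamma .
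\end{equation}

Let $m_t(y)$ be the mean of $u_t$ on the cell centred at $y$. Applying the Poincar\'e inequality in each variable, we get from \eqref{line} that
\begin{equation}\label{var}
\text{the mean of }|u_t-m_t(y)|^2\text{ on this cell is at most }CA/\ell .
\end{equation}
Consider two discs of the fixed radius in a line, at distance $R$ from each other. A chain of overlapping discs and the Cauchy-Schwarz inequality show that the means of $u_t$ on them differ by at most $C\sqrt{(1+R)A/\ell}$. Two points $y,y'\in X_t\cap U'$ can be joined in $U'$ by changing one coordinate at a time, with at most $2n$ changes: we first make the changes that increase the moduli of $z_1,\ldots,z_j$, and then the others. Averaging over the remaining variables at each step, we obtain
\[
|m_t(y)-m_t(y')|^2\le CA\big(|\Log_t(y)-\Log_t(y')|+1/\ell\big).
\]
By the Arzel\`a-Ascoli argument, after extraction there is a function $u_U$ on $\Delta_J$ with the stated H\"older bound, such that $m_t(y_t)\to u_U(x)$ whenever $y_t\in U'$ and $\Log_t(y_t)\to x$.

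We now glue these functions. Suppose that $U_1'$ and $U_2'$ contain a common point of some stratum $E_{J'}$, and let $x\in\Delta_{J'}$. There are points $y_t\in U'_1\cap U'_2$ with $\Log_t(y_t)\to x$. The two cells centred at $y_t$ overlap in a definite proportion of each. By \eqref{var}, $u_{U_1}(x)=u_{U_2}(x)$. Since $E_{J'}$ is connected, all the charts for which $U'$ meets $E_{J'}$ give the same function on $\Delta_{J'}$. So the $u_U$ define a continuous function $u$ on $\Delta$. The H\"older bound passes from the faces to the connected polyhedron $\Delta$, and (i) follows from \eqref{var}.

The convergence in (i) is uniform in $y_t$, by compactness. By \eqref{omega}, the density of $\mu_t$ in the coordinates $\zeta$ varies by a bounded factor on each cell. We cover $X_t$ by cells with bounded overlap and sum over them. This gives (ii), because $\Log_t-\Lambda_t$ tends to $0$ in measure.
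\end{proof}

From now on, $(X_t,d_t)$ converges to $(B,d)$, and $\Phi_t:X_t\to B$ are Borel $o(1)$-isometries.

\begin{corollary}\label{surj}
After extraction, there is a surjective map $p:\Sk\to B$ such that $d(p(x),p(x'))\le C|x-x'|^{1/2}$ and $d(\Phi_t,p\circ\Lambda_t)$ converges to $0$ in measure.
\end{corollary}

\begin{proof}
Let $(b^i)$ be a dense sequence in $B$, and choose $b^i_t\in X_t$ with $\Phi_t(b^i_t)\to b^i$. By Theorem~\ref{limit} and a diagonal argument, $d_t(b^i_t,\cdot)$ converges in measure to a function $u^i$ for each $i$, with a H\"older constant independent of $i$.

The map $b\mapsto(d(b^i,b))_i$ is a homeomorphism from $B$ onto a compact subset of $\R^{\mathbb N}$. Since $\mu_0$ has full support, the continuous map $x\mapsto(u^i(x))_i$ takes its values in this subset. So there is a unique map $p$ with $d(b^i,p(x))=u^i(x)$, and the convergence in measure follows. We have $d(p(x),p(x'))=\sup_i|u^i(x)-u^i(x')|$, which gives the H\"older bound.

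If $p(\Sk)$ missed a point of $B$, then some balls of fixed radius in $X_t$ would have measure tending to $0$. This contradicts \eqref{BG}.
\end{proof}

\section{Extremal sections}\label{sec-ext}

For a non-zero section $s_t\in H^0(X_t,L^k)$, put
\[
D_t:=-\frac1{k\ell}\log|s_t|_t .
\]
The function $-D_t$ is $\omega_t$-psh, and $dd^cD_t=\omega_t$ outside the zero set of $s_t$. Our goal in this section is the following result.

\begin{theorem}\label{extremal}
Let $x\in\Sk$ and $0<r\le c$. After extraction, there are an integer $k$, independent of $t$, and sections $s_t\in H^0(X_t,L^k)$ with the following properties.
\begin{itemize}
\item[(i)] $D_t\ge-r^2$ on $X_t$.
\item[(ii)] $D_t$ converges in measure to a function $D$ such that $D(x')\le C|x'-x|^{1/2}$ for all $x'\in\Sk$.
\item[(iii)] If $F_t$ is holomorphic on $X_t\setminus\{s_t=0\}$ and $\int|F_t|^2e^{-D_t/r^2}d\mu_t$ is bounded, then a subsequence of $F_t$ converges in measure to a constant.
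\end{itemize}
\end{theorem}

We comment on (iii). For an arbitrary choice of $s_t$, the limit of $F_t$ is only piecewise constant. For instance, on a long annulus $1/(1+z)$ is close to $1$ at one end and close to $0$ at the other. Such a jump would allow us to make $s_t$ smaller on part of the skeleton, and it will be excluded by minimality. We need two lemmas.

\begin{lemma}\label{OT}
Let $U$ be a chart whose index set corresponds to an $m$-dimensional face of $\Sk$. For $k\ge C$ and $y\in X_t\cap U'$, there is $s\in H^0(X_t,L^k)$ with $|s|_t(y)=1$ and $\int|s|_t^2\,d\mu_t\le e^{C\ell}$. The constant $C$ does not depend on $k$.
\end{lemma}

\begin{proof}
We use the following case of Ohsawa's extension theorem \cite{Oh}. Let $M$ be a Stein manifold of dimension $n$, let $g=(g_1,\ldots,g_n)$ be holomorphic functions vanishing at $y$, let $H$ be a semi-positive Hermitian line bundle, and let $e\in H_y$ have norm $1$. Then there is a holomorphic $H$-valued $n$-form $G$ with
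\[
G(y)=e\,dg_1\wedge\cdots\wedge dg_n,\qquad \int_M(1+|g|^2)^{-n-1}|G|^2\le C_n .
\]

Write $z_i=\xi_i/\xi_0$ for $1\le i\le n$, where the $\xi_i$ are sections of a fixed power $\cL^{k_1}$ and $\xi_0$ does not vanish on $\overline{U'}$. We take $M=X_t\setminus\{\xi_0=0\}$, $g_i=z_i-z_i(y)$, and $H=L^{k-(n+1)k_1}$ with the metric $|\cdot|_t$. Put $s:=\xi_0^{n+1}G/\Omega_t$.

We have $1+|g|^2\le C|\xi_0|_0^{-2}$. By Theorem~\ref{known} and Proposition~\ref{skeleton}(ii), it follows that $\int|s|_t^2d\mu_t\le e^{C\ell}$. In particular $s$ extends holomorphically to $X_t$. By \eqref{omega}, the quotient $dz_1\wedge\cdots\wedge dz_n/\Omega_t$ has modulus at least $c|t|$ at $y$. So $|s|_t(y)\ge e^{-C\ell}$, and it remains to rescale $s$.
\end{proof}

\begin{lemma}\label{locconst}
Fix $k\ge1$, and let $F_t$ be a quotient of two sections of $L^k$ on $X_t$. Assume that $\int_{Y_t}|F_t|^2d\mu_t$ is bounded, for some Borel sets $Y_t$ with $\mu_t(Y_t)\to1$. Then, after extraction, $\mu_0$-almost every point of $\Sk$ has a neighbourhood $Q$ such that $F_t$ converges in measure on $\Lambda_t^{-1}(Q)$ to a constant.
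\end{lemma}

\begin{proof}
Fix an $m$-dimensional face $\Delta_J$ of $\Sk$, say $J=\{0,\ldots,m\}$, and put $E:=E_J$. Fix a point $x\in\Delta_J$ whose coordinates $x_0,\ldots,x_m$ are linearly independent over $\Q$. Almost every point has this property. By a countable covering and a diagonal argument, it suffices to treat one neighbourhood of $x$. We may also assume that $F_t\not\equiv0$.

\emph{Step 1: an adapted basis.} Take $z_0,\ldots,z_m$ from a chart with index set $J$, and trivialize $\cL$ at the generic point of $E$. Let $V$ be the $\C(S)$-vector space of sections of $L^k$ on the generic fibre. Every non-zero $e\in V$ is a finite sum $\sum u_\gamma z^\gamma$, where $\gamma\in\Z^{m+1}$ and the $u_\gamma$ are units at the generic point of $E$. Exactly one of these exponents minimizes $\langle\gamma,x\rangle$. The minimum is $v_x(e)$, where $v_x$ is the monomial valuation with weights $x$; see \cite{MN}.

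This valuation defines a norm on $V\otimes\C((t))$. A norm on a finite-dimensional space over a complete discretely valued field has an orthogonal basis (see \cite{BE}). Orthogonality is an open condition, so we can find such a basis $e_1,\ldots,e_N$ in $V$. It restricts to a basis of $H^0(X_t,L^k)$ for small $t$.

Let $u_jz^{\gamma_j}$ be the leading term of $e_j$. Multiplying $e_j$ by a power of $t=z_0\cdots z_m$, we arrange that the component of index $0$ of $\gamma_j$ vanishes. By orthogonality, the restrictions $u_j|_E$ that correspond to the same exponent are linearly independent over $\C$.

\emph{Step 2: asymptotics of sections.} The asymptotic relations below are uniform for $y\in X_t$ such that $\Log_t(y)$ is close to the point under consideration and $y$ stays in a compact subset of a suitable Zariski open subset of $\cX$ meeting $E$. By Proposition~\ref{skeleton}(ii), they then hold in measure. For such $y$, the modulus $|z^\gamma|$ is comparable to $\exp(-\ell\langle\gamma,\Log_t(y)\rangle)$. Hence there is a neighbourhood $Q_0$ of $x$ over which
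\[
e_j=z^{\gamma_j}\big(u_j+o(1)\big).
\]

Consider sections $\sum c_j(t)e_j$ with $\max_j|c_j(t)|=1$. For each exponent $\gamma$ among the $\gamma_j$, put $\lambda_\gamma:=\max_{\gamma_j=\gamma}|c_j(t)|$. After extraction, $\ell^{-1}\log\lambda_\gamma$ has a limit $l_\gamma\in[-\infty,0]$. When $l_\gamma$ is finite, we can also assume that $c_j/\lambda_\gamma$ converges for each $j$ with $\gamma_j=\gamma$.

The affine functions $l_\gamma-\langle\gamma,\cdot\rangle$ with $l_\gamma$ finite have distinct gradients on $\Delta_J$. So outside finitely many hyperplanes of $Q_0$, one of them is strictly larger than the others. Near such a point the section equals $\lambda_\gamma z^\gamma(u+o(1))$, where $u$ is a non-trivial linear combination of the $u_j$ with $\gamma_j=\gamma$. By Step 1, $u|_E\ne0$.

\emph{Step 3: the quotient.} Applying Step 2 to the numerator and the denominator, we get, near every point of $Q_0$ outside finitely many hyperplanes,
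\[
F_t=\lambda_tz^\gamma\big(u+o(1)\big).
\]
Here $\lambda_t>0$, the component of index $0$ of $\gamma$ vanishes, and $u$ is a rational function with $u|_E\ne0$. Only finitely many such expressions occur.

If $\gamma\neq0$, then after extraction and outside one more hyperplane, $|\lambda_tz^\gamma|$ tends locally to $0$ or to $\infty$. If $\gamma=0$, we can assume that $\lambda_t\to\lambda\in[0,\infty]$. The $L^2$ bound excludes the limit $\infty$ in both cases. If $\gamma=0$ and $0<\lambda<\infty$, the same bound and Proposition~\ref{skeleton}(ii) show that $u|_E$ is square integrable for $|\Omega_J|^2$. It is then constant by Proposition~\ref{skeleton}(iii). In all cases $F_t$ converges locally in measure to a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extremal}]
Choose an $m$-dimensional face $\Delta_J$ of $\Sk$ containing $x$, and a chart $U$ with index set $J$. The function $-\varphi_t$ is $\omega_t$-psh and bounded, so Theorem~\ref{limit} applies to $\varphi_t$. Let $\varphi$ be the limit. By part (i) of that theorem, we can choose $y_t\in X_t\cap U'$ with
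\[
\Log_t(y_t)\to x,\qquad \varphi_t(y_t)\to\varphi(x).
\]
Fix $k\ge Cr^{-4}$ with $C$ large, and put $q:=1/(r^4k\ell)$. Then $q\to0$ as $t\to0$. Let $s_t$ minimize
\[
N(s):=\int_{X_t}|s|_t^q\,d\mu_t\quad\text{among all }s\in H^0(X_t,L^k)\text{ with }|s|_t(y_t)=1 .
\]
A minimizer exists because $N$ is continuous and proper. Note that $|s_t|_t^q=e^{-D_t/r^4}$ and $D_t(y_t)=0$.

\emph{Proof of (i).} By Lemma~\ref{OT} and H\"older's inequality, $N(s_t)\le e^{C\ell q}\le e$. We apply Lemma~\ref{harnack} to $-D_t$ on the ball of radius $r^2$ centred at a minimum point of $D_t$. The mean of $D_t-\min D_t$ on this ball is at most $Cr^4$. By Jensen's inequality and \eqref{BG},
\[
e\ge N(s_t)\ge c\,r^{4n}e^{-\min D_t/r^4}.
\]
Hence $\min D_t\ge-Cr^4\log(1/r)\ge-r^2$.

\emph{Proof of (ii).} On $X_t\cap U$, the function $\varphi_t-D_t=(k\ell)^{-1}\log|s_t|_0$ differs from a psh function by $O(1/\ell)$. We apply the sub-mean value inequality on the cell centred at $y_t$. The mean of $\varphi_t$ on this cell and the value $\varphi_t(y_t)$ both tend to $\varphi(x)$. So the mean of $-D_t$ on the cell is at least $-o(1)$.

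For $M\ge1$, let $\kappa_M$ be a smooth convex non-decreasing function on $\R$ which is the identity on $[-M,\infty)$ and is constant on $(-\infty,-M-1]$. The function $\kappa_M(-D_t)$ is smooth, $\omega_t$-psh, bounded by $M+1$, and at least $-D_t$. By Theorem~\ref{limit}, it has a limit $u$ with $u(x)\ge0$ and with H\"older constant $C\sqrt M$. We fix $M$, depending only on the degeneration, so large that this forces $u>-M$ on $\Sk$. Then $D_t$ converges in measure to $D:=-u$, which satisfies (ii).

\emph{Proof of (iii).} For small $t$, we have $e^{-D_t/r^2}=|s_t|_t^{qr^2}$ with $qr^2<2$. So $F_ts_t$ is square integrable, and it extends to a holomorphic section on $X_t$. By (ii), the weight $e^{-D_t/r^2}$ is bounded from below on sets whose measure tends to $1$. Thus Lemma~\ref{locconst} applies to $F_t$.

Let $Q$ be an open subset of $\Sk$ over which $F_t$ converges in measure to a constant $b$. We claim that $F_t(y_t)\to b$. This proves (iii), since it shows that all the constants given by Lemma~\ref{locconst} are equal.

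Suppose instead that $|F_t(y_t)-b|$ stays bounded away from $0$ along a subsequence. Put
\[
G_t:=\frac{F_t-b}{F_t(y_t)-b}.
\]
Then $G_ts_t$ is a holomorphic section with norm $1$ at $y_t$. By minimality of $s_t$,
\begin{equation}\label{jensen}
\int_{X_t}\frac{|G_t|^q-1}{q}\,e^{-D_t/r^4}\,d\mu_t\ge0 .
\end{equation}
Since $q\le1$, we have $(|G_t|^q-1)/q\le|G_t|$. By (i) and the hypothesis on $F_t$, the integrals $\int|G_t|e^{-D_t/r^4}d\mu_t$ are bounded by some constant $A_1$. On the other hand, $G_t$ converges to $0$ in measure over $Q$. Let $0<\eta<1$. By (ii), for small $t$ the set $\{|G_t|\le\eta\}$ has mass at least $A_2>0$ for the measure $e^{-D_t/r^4}\mu_t$, with $A_2$ independent of $\eta$. So \eqref{jensen} gives
\[
0\le A_1+A_2\,\frac{\eta^q-1}{q}.
\]
Letting $t\to0$, we get $0\le A_1+A_2\log\eta$. This is false for small $\eta$, and the claim follows.
\end{proof}

\section{Poincar\'e inequality for complex Sobolev functions}\label{sec-poin}

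In this section we fix $x$, $r$ and $s_t$ as in Theorem~\ref{extremal}, and we put
\[
\nu_t:=e^{-D_t/r^2}\mu_t .
\]
By Theorem~\ref{extremal}(i), $\nu_t\le e\,\mu_t$. We state the Poincar\'e inequality in the form in which we will use it.

\begin{theorem}\label{poincare}
Let $w_t$ be smooth functions such that $T_t:=r^{-2}\omega_t+dd^cw_t$ is a K\"ahler form. Let $h_t:X_t\to[0,1]$ be Lipschitz functions with
\[
dh_t\wedge d^ch_t\le\tau_tT_t ,
\]
where the $\tau_t\ge0$ are Borel functions. Assume that $w_t$ and $\tau_t$ are bounded independently of $t$. Then
\[
\min\Big\{\int_{\{h_t=0\}}e^{-w_t}d\nu_t,\ \int_{\{h_t=1\}}e^{-w_t}d\nu_t\Big\}\le2\int_{X_t}\tau_te^{-w_t}d\nu_t+o(1).
\]
\end{theorem}

\begin{proof}
It suffices to show that every subsequence has a further subsequence along which the inequality holds. The manifold $X_t\setminus\{s_t=0\}$ is Stein. On it, the weight $D_t/r^2+w_t$ is smooth and its $dd^c$ equals $T_t$. We apply H\"ormander's estimate for $(n,1)$-forms \cite{De} to $\overline\partial h_t\wedge\Omega_t$. Since $\mu_t$ is proportional to $|\Omega_t|^2$, we obtain a holomorphic function $F_t$ on $X_t\setminus\{s_t=0\}$ such that
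\[
\int|h_t-F_t|^2e^{-w_t}d\nu_t\le\int\tau_te^{-w_t}d\nu_t .
\]
In particular $\int|F_t|^2d\nu_t$ is bounded. By Theorem~\ref{extremal}(iii), after extraction $F_t$ converges in measure to a constant $b$. The function $h_t$ and the density of $e^{-w_t}\nu_t$ with respect to $\mu_t$ are uniformly bounded. Therefore
\[
\int|h_t-b|^2e^{-w_t}d\nu_t\le\int\tau_te^{-w_t}d\nu_t+o(1).
\]
We conclude by using $|b|^2+|1-b|^2\ge1/2$.
\end{proof}

Applied to the distance function, this inequality shows that $\nu_t$ lives on a ball of radius comparable to $r$. Choose $b_t\in X_t$ with $\Phi_t(b_t)\to p(x)$, and write $B_\rho:=B_t(b_t,\rho)$. After extraction, $\mu_t(B_r)$ has a limit $v$, and $0<v\le1$ by \eqref{BG}.

\begin{corollary}\label{local}
After extraction, we have $\lim\nu_t(B_r)\ge cv$, and
\[
\lim\nu_t(X_t\setminus B_{jr})\le C(2/3)^jv\qquad\text{for every integer }j\ge1 .
\]
The constants do not depend on $x$ or $r$.
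\end{corollary}

\begin{proof}
By Corollary~\ref{surj} and Theorem~\ref{extremal}(ii), most points over a small neighbourhood of $x$ lie in $B_r$ and satisfy $D_t\le r^2$. Since also $D_t\ge-r^2$ everywhere, Lemma~\ref{harnack} shows that the mean of $D_t$ on $B_r$ is at most $Cr^2$. Jensen's inequality gives the first assertion.

After extraction, the limits $A_j:=\lim\nu_t(B_{jr})$ and $A:=\lim\nu_t(X_t)$ exist. By \eqref{BG}, $A_j\le ej^{2n}v$. We apply Theorem~\ref{poincare} with $w_t=0$, with
\[
h_t=\min\big\{1,\big(d_t(b_t,\cdot)/r-j\big)_+\big\},
\]
and with $\tau_t$ the indicator function of $B_{(j+1)r}\setminus B_{jr}$. This gives
\[
\min\{A_j,\,A-A_{j+1}\}\le2(A_{j+1}-A_j).
\]
As long as $A_j\le A-A_{j+1}$, we have $A_{j+1}\ge\frac32A_j$. Since $A_1\ge cv$ and $A_j\le ej^{2n}v$, this stops at some index $j_0\le C$. Then $A\le A_{j_0}+A_{j_0+1}\le Cv$. For $j\ge j_0$ the minimum equals $A-A_{j+1}$, and so $A-A_{j+1}\le\frac23(A-A_j)$. The second assertion follows.
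\end{proof}

\section{Oscillation estimate}\label{sec-osc}

We now show that limits of bounded $\omega_t$-psh functions are continuous for the distance of $B$.

\begin{theorem}\label{osc}
Let $f_t$ be smooth $\omega_t$-psh functions with $|f_t|\le C$, converging in measure to a continuous function $f$ on $\Sk$. There is $\alpha>0$, depending only on the degeneration, such that for all $x,x'\in\Sk$ and all integers $j\ge1$,
\[
d\big(p(x),p(x')\big)<2^{-j}\quad\Longrightarrow\quad|f(x)-f(x')|\le Cj^{-\alpha}.
\]
\end{theorem}

The idea is as follows. Suppose that $f(x)$ is smaller than the supremum of $f_t$ on small balls about $p(x)$. Then $f_t$ has a well whose volume is at least a power of the radius. Exponential integrability forces the supremum to drop by at least a constant times $1/j$ at the $j$-th dyadic scale. This is impossible, because $f_t$ is bounded and $\sum1/j$ diverges.

\begin{proof}
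By Theorem~\ref{limit}, $f$ is $1/2$-H\"older with constant $C$. Fix $x\in\Sk$, and define $b_t$ and $B_\rho$ as in Section~\ref{sec-poin}. After extraction, the limits
\[
M_j:=\lim_{t\to0}\ \sup_{B_{2^{-j}}}f_t
\]
exist for all $j\geq0$. They are bounded and non-increasing in $j$. By Corollary~\ref{surj},
\begin{equation}\label{upper}
f(x')\le M_j\qquad\text{whenever }d\big(p(x),p(x')\big)<2^{-j}.
\end{equation}
Put $\delta_j:=M_{j-1}-M_j+4^{-j}$. We claim that, for $j\ge C$,
\begin{equation}\label{claim}
M_{j-1}-f(x)\le Cj\,\delta_j .
\end{equation}

Let $R$ be a large integer and let $0<\epsilon\le1/4$. Both will be chosen depending only on the degeneration. Put
\[
r:=2^{-j}/R,\qquad \lambda:=\epsilon/\delta_j\le\frac1{4r^2},\qquad g_t:=\lambda(f_t-M_{j-1}).
\]
Let $D_t$, $\nu_t$ and $v$ be associated with $x$ and $r$ as in Section~\ref{sec-poin}.

\emph{Step 1: $g_t$ is bounded on most of the mass of $\nu_t$.} By Lemma~\ref{harnack}, for small $t$ the mean of $|g_t|$ on $B_{Rr}=B_{2^{-j}}$ is at most $C\epsilon$. Using Chebyshev's inequality, \eqref{BG} and Corollary~\ref{local}, we get for small $t$
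\begin{equation}\label{theta}
\nu_t\{|g_t|>1\}\le\theta v,\qquad \nu_t\{|g_t|\le1\}\ge(c-\theta)v,
\end{equation}
where $\theta:=C\big((2/3)^R+\epsilon R^{2n}\big)$. We can make $\theta$ as small as we wish by choosing first $R$ and then $\epsilon$.

\emph{Step 2: exponential integrability.} Let $\kappa$ be a smooth convex function on $\R$ with $\kappa(0)=0$, $1\le\kappa'\le2$, and $\kappa''\ge1/2$ on $[-2,-1]$. Put $w_t:=\kappa(g_t)$. These functions are bounded independently of $t$. Since $dd^cg_t\ge-\lambda\omega_t$, we have
\[
T_t=r^{-2}\omega_t+dd^cw_t\ge\tfrac12r^{-2}\omega_t+\kappa''(g_t)\,dg_t\wedge d^cg_t .
\]
So Theorem~\ref{poincare} applies to $h_t:=\min\{1,(-g_t-1)_+\}$, with $\tau_t$ equal to twice the indicator function of $\{-2<g_t<-1\}$. We have $|w_t|\le2|g_t|$. By \eqref{theta}, it follows that
\[
\min\Big\{e^{-2}(c-\theta)v,\ \int_{\{g_t\le-2\}}e^{-w_t}d\nu_t\Big\}\le4e^4\theta v+o(1).
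\]
We fix $R$ and $\epsilon$ so that $4e^4\theta<\min\{1,e^{-2}(c-\theta)\}$. Then, for small $t$, the integral on the left is at most $1$. Since $w_t\le g_t$ where $g_t\le0$, and $\nu_t\le e\mu_t$, we conclude that
\[
\int_{X_t}e^{-g_t}d\nu_t\le C .
\]

\emph{Step 3: proof of \eqref{claim}.} We let $t\to0$ in the last inequality and use Fatou's lemma:
\[
\int_{\Sk}\exp\big(\lambda(M_{j-1}-f)-D/r^2\big)\,d\mu_0\le C .
\]
On the ball of $\Sk$ with centre $x$ and radius $r^4$, we have $D\le Cr^2$ and $f\le f(x)+Cr^2$. This ball has measure at least $cr^{4m}$, and $\lambda r^2\le1$. Hence
\[
\lambda\big(M_{j-1}-f(x)\big)\le C\log(1/r)\le Cj ,
\]
which is \eqref{claim}.

\emph{Step 4: iteration.} Put $\eta_j:=M_j-f(x)$. This sequence is bounded, and it is non-negative by \eqref{upper}. Inequality \eqref{claim} can be written as
\[
\eta_j\le\Big(1-\frac1{Cj}\Big)\eta_{j-1}+4^{-j}.
\]
Taking $C\ge1$ and $\alpha:=1/(2C)$, we deduce that $j^\alpha\eta_j\le(j-1)^\alpha\eta_{j-1}+j^\alpha4^{-j}$ for large $j$. So $j^\alpha\eta_j$ is bounded by a constant depending only on the degeneration. By \eqref{upper}, $f(x')-f(x)\le Cj^{-\alpha}$ whenever $d(p(x),p(x'))<2^{-j}$. Exchanging the roles of $x$ and $x'$ finishes the proof.
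\end{proof}

\section{Proof of main results}\label{sec-main}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $p:\Sk\to B$ be the map given by Corollary~\ref{surj}. It is surjective and satisfies the upper bound.

Fix $i\in I$, and let $x_{i,t}:=-\ell^{-1}\log|\sigma_i|$ be the $i$-th coordinate of $\Log_t$. On $X_t$, the form $\ell\,dd^cx_{i,t}$ is the restriction of a fixed smooth form on $\cX$. So $dd^cx_{i,t}\ge-C\ell^{-1}\omega_{\FS}$. For a small constant $c>0$, the two functions
\[
-\varphi_t\qquad\text{and}\qquad c\,x_{i,t}-\varphi_t
\]
are therefore $\omega_t$-psh. They are smooth and uniformly bounded. By Theorem~\ref{limit}, after extraction they converge in measure to functions whose difference is $cx_i$. We apply Theorem~\ref{osc} to both, for every $i\in I$, and obtain
\[
d\big(p(x),p(x')\big)<2^{-j}\quad\Longrightarrow\quad|x-x'|\le Cj^{-\alpha}.
\]
This is the required lower bound, with $\beta=1/\alpha$. In particular $p$ is injective. A continuous bijection between compact metric spaces is a homeomorphism, so the proof is complete.
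\end{proof}

\begin{proof}[Proof of Corollary~\ref{sphere}]
Under these hypotheses, $\Sk$ is an $n$-dimensional pseudo-manifold with the rational homology of $S^n$, by Nicaise-Xu \cite{NX}. For $n=3$ it is homeomorphic to $S^3$, by Koll\'ar-Xu \cite{KX}. The result follows from Theorem~\ref{main}.
\end{proof}

\end{document}
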